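\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\g{\mathfrak g}
\def\gl{\mathfrak l}
\def\n{\mathfrak n}
\def\gu{\mathfrak u}
\def\gb{\mathfrak b}
\def\U{\mathcal U}
\def\M{\mathcal M}
\def\V{\mathcal V}
\def\F{\mathcal F}
\def\Il{\mathcal I_\lambda}
\def\Imin{I^{\min}}
\def\la{\lambda}
\def\der{\partial}
\def\Ad{\operatorname{Ad}}
\def\Re{\operatorname{Re}}
\def\ff{\mathbf f}
\def\KK{\mathbf K}
\def\bra{\langle}
\def\ket{\rangle}

\begin{document}

\title[Bessel functions of $GL(n)$]
{Bessel functions of $GL(n)$, Kloosterman integrals and quantum differential
equations for partial flag varieties}
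\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Kuznetsov formula, Bessel functions, Whittaker functions, quantum
differential equations, hypergeometric solutions}
\subjclass[2020]{11F72, 22E30, 33C70, 14N35}

\begin{abstract}
The Kloosterman terms of the Kuznetsov trace formula for $GL(n)$ are indexed by
the compositions of $n$. For every $n$ and every composition, over $\R$ and over
$\C$, we prove that the archimedean weight of such a term is the integral of the
spectral test function against a Bessel function, and we compute that function.
Over $\R$, it is a coordinate of a hypergeometric solution of the equivariant
quantum differential equations of a partial flag variety. The solution is
labeled by an explicit class in $K$-theory.

The Bessel function is constructed from a finiteness theorem for distributions
on a unipotent orbit. It is identified by its principal term and by the fact that
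it is an entire function of the spectral parameters.
\end{abstract}

\maketitle

{\small\tableofcontents\par}

\section{Introduction}

The Kuznetsov trace formula relates Fourier coefficients of automorphic forms to
Kloosterman sums. For $GL(2)$, the weights on its two sides are linked by an
integral transform whose kernel is a classical Bessel function
\cite{Ku,CPS,BM}, and applications depend on knowing this kernel. For $GL(n)$,
see \cite[Chapter 11]{Go}, the Kloosterman terms are indexed by the compositions
$\la$ of $n$. The weight of such a term is an oscillating integral, over a
unipotent group, of a wave packet of Whittaker functions. To get a kernel, one
wants to integrate each Whittaker function of the packet separately, but those
integrals do not converge absolutely. The problem is to give them a meaning, to
justify the interchange, and to evaluate the result.

J.\,Buttcane solved this problem for $n=3$ in \cite{B1}. In \cite{B2} he
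described the expected theory for all $n$ in a list of conjectures. The main ones
say that the two integrations can be interchanged, that the kernel is a
combination of $n!/(\la_1!\cdots\la_r!)$ Frobenius series solving a system of
differential equations, and that the kernels of other generic representations
come from those of the principal series by analytic continuation. He found the
leading coefficients implied by these conjectures and proved most of the
conjectures for $\la=(1,\dots,1)$, where the series are those of \cite{Ha}. He
treated $n=4$ in \cite{B3}. For $\la=(1,n-1)$ and $(n-1,1)$, the kernel is that
of the Voronoi summation formula, see \cite{Q}. As far as we know, the other
compositions were open for $n\ge5$. For Bessel functions over $p$-adic and finite
fields see \cite{Ba,LM,Z}.

In this paper we construct and compute the kernels for all $n$ and $\la$. The
answer comes from another subject. V.\,Tarasov and A.\,Varchenko \cite{TV} solved
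the equivariant quantum differential equations of a partial flag variety by sums
of residues of a product of Gamma functions. The sum attached to one torus fixed
point has poles in the equivariant parameters. Their key observation is that the
combinations of these sums labeled by $K$-theory classes are entire. We show that
the absence of poles determines the series, and we use this to recognize the
Bessel function as one of their solutions.

Let $G=GL(n,\R)$ and $\tau=2\pi\sqrt{-1}$. Let $N$ be the upper unitriangular
subgroup, with the character $\psi(v)=\exp\tau(v_{12}+\dots+v_{n-1,n})$. Fix a
composition $\la=(\la_1,\dots,\la_r)$ of $n$ with $r\ge2$ positive parts. Let $U$
be the group of block upper unitriangular matrices with diagonal blocks of sizes
$\la_1,\dots,\la_r$. For $y_1,\dots,y_r\in\R^\times$, put
\[
y=\operatorname{diag}(y_11_{\la_1},\dots,y_r1_{\la_r}),\qquad
w=\begin{pmatrix}0&\cdots&1_{\la_r}\\ \vdots&&\vdots\\ 1_{\la_1}&\cdots&0\end{pmatrix},
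\]
with identity blocks on the antidiagonal of $w$. The weights in the Kuznetsov
formula are the \emph{Kloosterman integrals} $\int_Uf(wyu)\overline{\psi(u)}\,du$
of functions with $f(vg)=\psi(v)f(g)$ for $v\in N$. Let $\Delta$ be the
polynomial \eqref{Delta}, and let $\phi\in C_c^\infty(\R)$ equal $1$ near $0$.

\begin{thm}\label{th1}
For every irreducible generic representation $V$ of $G$ there is a real analytic
function $K_\la(y;V)$ such that
\[
\int_UW(wyu)\,\phi\bigl(\Delta(u)/R\bigr)\,\overline{\psi(u)}\,du
\,=\,K_\la(y;V)\,W(1)+O(R^{-A}),\qquad R\to\infty,
\]
for all $W$ in the Whittaker model of $V$ and all $A>0$. If
$f=\int W_\omega\,d\omega$ is a wave packet of Whittaker functions of
representations $V_\omega$ and its Kloosterman integral converges absolutely, then
that integral equals $\int K_\la(y;V_\omega)\,W_\omega(1)\,d\omega$.
\end{thm}

This is proved in Section \ref{sBessel}, where wave packets are defined.
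Analyticity in $y$ follows from Lemma \ref{system}.

Every such $V$ is a quotient of a principal series induced from characters
$\chi_a(t)=|t|^{\mu_a}\operatorname{sgn}(t)^{\varepsilon_a}$, $a=1,\dots,n$. Set
\begin{gather}
\label{gamma}
\gamma(\chi_a,\chi_b)=(2\pi)^{\mu_b-\mu_a}\,\Gamma(\mu_a-\mu_b)
\bigl((-1)^{\varepsilon_a}e^{\tau(\mu_a-\mu_b)/4}
+(-1)^{\varepsilon_b}e^{\tau(\mu_b-\mu_a)/4}\bigr),\\
\label{Qrho}
q_i=\frac{y_{i+1}}{y_i},\qquad Q_i=\tau^{\la_i}(-\tau)^{\la_{i+1}}q_i,\qquad
\varrho(y)=\prod_{i<j}|y_j/y_i|^{\la_i\la_j/2}.
\end{gather}
Let $\Il$ be the set of ordered partitions $I=(I_1,\dots,I_r)$ of $\{1,\dots,n\}$
with $|I_i|=\la_i$. Write $a\prec_Ib$ if $a\in I_i$, $b\in I_j$ and $i<j$. Put
\begin{equation}\label{CI}
C_I(y;\chi)=\prod_{i=1}^r\,\prod_{a\in I_i}\chi_a(y_i)\,
\prod_{a\prec_Ib}\gamma(\chi_a,\chi_b).
\end{equation}

\begin{thm}\label{th2}
We have
\begin{equation}\label{main}
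K_\la(y;V)\,=\,\varrho(y)\sum_{I\in\Il}C_I(y;\chi)\,J_I(Q;\mu),
\end{equation}
where $J_I$ is the hypergeometric series \eqref{JI}. The sum is an entire
function of $\mu$, and the formula holds for all $\mu$.
\end{thm}

Theorem \ref{th2} follows from Corollary \ref{expansion} and Theorem \ref{rigid}.
Its analogue over $\C$ is Theorem \ref{complex}.

For example, let $n=2$, $\mu=(\nu,-\nu)$, $\varepsilon=0$ and $q=y_2/y_1<0$. Then
\eqref{main} is Kuznetsov's kernel
\[
\frac{\pi|q|^{1/2}}{\sin\pi\nu}
\bigl(J_{-2\nu}(4\pi|q|^{1/2})-J_{2\nu}(4\pi|q|^{1/2})\bigr),
\]
where $J_{\pm2\nu}$ are the classical Bessel functions. The case of two blocks is
written out in Section \ref{example}.

These theorems establish the three assertions of Buttcane's program listed above,
in the following form. The interchange uses the cutoff of Theorem \ref{th1}, and
the differential equations are the first order system \eqref{ode}. It is suggested
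in \cite{B3} that for $n=4$ a certain strong form of the interchange may fail, and
that the scalar equations derived there may have additional solutions. We make no
claim about those two variants.

The proof has three steps. First, we show that the distributions on the orbit
$NwyU$ with polynomial coefficients form a finitely generated module over the
enveloping algebra. This extends the Kloosterman integral to all functions of
moderate growth. The argument is modeled on the continuation of Jacquet integrals
by tensoring with finite-dimensional representations, see
\cite[Chapter 15]{W}. Second, the Whittaker vectors of this module give
differential equations for $K_\la$, and the limit $q\to0$ gives its principal term.
Third, we compare two entire functions with the same principal term. The
comparison is a variant of Givental's recursion on poles \cite{Gi1}.

Relations between Whittaker functions and quantum cohomology of flag varieties go
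back to \cite{Gi2}. For partial flag varieties they were developed in
\cite{R,GLO,Te,LT,Ch1,Ch2}, and they suggest that the same differential equations
should appear here. The series $J_I$ are the fixed point components of the
$J$-function of \cite{BCK}. We use no mirror theorem. The only input from this
subject is Theorem \ref{TVthm}, quoted from \cite{TV}.

Section \ref{sPrelim} fixes notation and lists the results we quote. Section
\ref{sModule} proves the finiteness theorem, and Section \ref{sBessel} constructs
the Bessel functions. Their differential equations are derived in Section
\ref{sODE} and solved in Section \ref{sCompare}. Section \ref{sComplex} treats
$GL(n,\C)$. Appendix \ref{app} contains a lemma on resonances.

\section{Whittaker functions and hypergeometric solutions}\label{sPrelim}

\subsection{Notations}
Put $\la^{(i)}=\la_1+\dots+\la_i$, $\;I^{(i)}=I_1\cup\dots\cup I_i$, and
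$\mu(A)=\sum_{a\in A}\mu_a$. Let $\Imin\in\Il$ be the partition into consecutive
intervals. Let $\mu_I$ be the list of the $\mu_a$ for $a\in I_1$, followed by those
for $a\in I_2$, and so on. Let $S_\la=S_{\la_1}\times\dots\times S_{\la_r}$. For
$d\in\Z_{\ge0}^{r-1}$, put $|d|=\sum d_i$.

A \emph{resonance hyperplane} is a hyperplane $\mu(A)-\mu(B)=k$, where $k\in\Z$ and
$A,B$ are disjoint nonempty sets of equal size. These hyperplanes form a locally
finite family. We call $\mu$ \emph{generic} if it lies on none of them.

Let $L$ be the block diagonal subgroup of type $\la$. Let $N_L=N\cap L$, let
$\bar B_L$ be the lower triangular subgroup of $L$, and let $\bar U$ be the
transpose of $U$. Gothic letters denote complexified Lie algebras, $E_{ab}$ are the
matrix units, and $Z(\g)$ is the center of the enveloping algebra $\U(\g)$.
Unipotent groups carry the Lebesgue measure in the matrix entries. Permutations
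are identified with permutation matrices, and $w_0$ is the longest one. The
element $w_L=w_0w$ is the longest permutation in $L$.

\subsection{Principal series}\label{sPS}
Representations are smooth admissible Fr\'echet representations of moderate
growth. Let $V_\chi$ be obtained from $\chi=(\chi_1,\dots,\chi_n)$ by normalized
induction from the upper triangular subgroup. Call $\mu$ \emph{dominant} if
$\Re\mu_1>\dots>\Re\mu_n$. We use three standard facts.

\smallskip
(W1) The Jacquet integral $\ell_\chi(F)=\int_NF(w_0v)\overline{\psi(v)}\,dv$,
$F\in V_\chi$, converges absolutely for dominant $\mu$. It extends to an entire
family of nonzero continuous functionals. Every continuous
$(N,\psi)$-equivariant functional on $V_\chi$ is a multiple of $\ell_\chi$. See
\cite{J} and \cite[Theorem 15.4.1]{W}.

\smallskip
Put $W_F(g)=\ell_\chi(g\cdot F)$. Let $\|g\|$ be the larger of the norms of $g$ and
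$g^{-1}$. By continuity of $\ell_\chi$, there are $k$ and a continuous seminorm $p$
with $|W_F(g)|\le\|g\|^kp(F)$, locally uniformly in $\mu$.

\smallskip
(W2) Every irreducible representation $V$ is a quotient of some $V_\chi$, by
Casselman's subrepresentation theorem. If $V$ is generic, then by (W1) its
Whittaker model is $\{W_F:F\in V_\chi\}$.

\smallskip
(W3) Let $\mu$ be dominant and let $\sigma$ be a permutation. Put
$M_\sigma F(g)=\int F(\sigma^{-1}vg)\,dv$, the integral being over
$N\cap\sigma N^{t}\sigma^{-1}$. Then $M_\sigma F\in V_{\sigma\chi}$, where
$(\sigma\chi)_{\sigma(a)}=\chi_a$, and
\begin{equation}\label{FE}
\ell_{\sigma\chi}(M_\sigma F)\,=\,\ell_\chi(F)
\prod_{a<b,\ \sigma(a)>\sigma(b)}\gamma(\chi_a,\chi_b).
\end{equation}
This is the functional equation of \cite{J,Sh}. We check its normalization.
Permutation matrices multiply without signs, so it is enough to take $n=2$. Let
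$v(t)=1+tE_{12}$. The Bruhat decomposition gives
\[
M_{w_0}F\bigl(w_0v(t)\bigr)=\chi_1(-1)\int(\chi_1/\chi_2)(s)\,
F\bigl(w_0v(t+s)\bigr)\frac{ds}{|s|}.
\]
The Fourier transform in $t$ produces the factor
\begin{equation}\label{Tate}
\chi_1(-1)\int(\chi_1/\chi_2)(s)\,e^{\tau s}\,\frac{ds}{|s|}
\,=\,\gamma(\chi_1,\chi_2).
\end{equation}

\subsection{Hypergeometric series}
Let $(x)_k=\Gamma(x+k)/\Gamma(x)$ for $k\in\Z$. For $I\in\Il$, define
\begin{equation}\label{JI}
J_I(Q;\mu)=\sum_l\,\prod_{i=1}^{r-1}\prod_{a\in I^{(i)}}Q_i^{\,l^{(i)}_a}\,
\frac{\prod_{b\in I^{(i)},\,b\ne a}\,(1+\mu_b-\mu_a)_{l^{(i)}_a-l^{(i)}_b}}
{\prod_{c\in I^{(i+1)}}(1+\mu_c-\mu_a)_{l^{(i)}_a-l^{(i+1)}_c}}\,.
\end{equation}
The sum is over the integers $l^{(i)}_a$, $a\in I^{(i)}$, with
$l^{(i)}_a\ge l^{(i+1)}_a$ and $l^{(r)}_a=0$. Given $p_1,\dots,p_r\in\C^\times$
with chosen logarithms, put
\begin{equation}\label{PsiI}
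\Psi_I(p;\mu)=J_I(Q;\mu)\prod_{i=1}^rp_i^{\,\mu(I_i)}
\prod_{a\prec_Ib}\Gamma(\mu_a-\mu_b),\qquad
Q_i=(-1)^{\la_i+\la_{i+1}}\frac{p_{i+1}}{p_i}.
\end{equation}
This is the Jackson integral of the limiting master function of
\cite[Sections 5.2, 5.3]{TV} at $\kappa=1$, $z=\mu$. In the notation there, it is
the coordinate of the solution $\Psi^\circ_I$ at the vector $v_{\Imin}$, whose
weight function is $1$.

\begin{thm}[{\cite[Theorem 5.13, Proposition 5.17]{TV}}]\label{TVthm}
{\rm(i)} The function
$J_I(Q;\mu)\big/\prod_{a\prec_Ib}\Gamma(1+\mu_b-\mu_a)$ is entire in $(Q,\mu)$.

{\rm(ii)} For every $S_\la$-invariant Laurent polynomial $P$ in $n$ variables, the
function $\Psi_P=\sum_IP(e^{\tau\mu_I})\,\Psi_I(p;\mu)$ is entire in $\mu$.
\end{thm}

Here $P$ represents a class in the equivariant $K$-theory of the variety of flags
of type $\la$.

\begin{lem}\label{decayJ}
For $d\ne0$, the coefficient of $Q^d$ in $J_I(Q;t\mu)$ is $O(1/t)$ as
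$t\to\infty$, provided the $\mu_a$ are distinct.
\end{lem}

\begin{proof}
Consider a term with $\sum_al^{(i)}_a=d_i$. The numerators in \eqref{JI} have total
degree zero in $t$. The subscripts in the denominators add up to
$\sum_i(\la_i+\la_{i+1})d_i\ge2|d|$. The factors with $c=a$ do not depend on $t$,
and their subscripts add up to at most $|d|$. So the term is $O(t^{-|d|})$.
\end{proof}

\section{Distributions on a unipotent orbit}\label{sModule}

\subsection{The spaces $\F_q$}
Put $N'=w^{-1}Nw=N_L\bar U$, so that $\g=\n'\oplus\bar\gb_L\oplus\gu$. The simple
root vectors of $\n'$ are the $E_{a,a+1}$ that lie in $\gl$ and the vectors
\[
Y_i=E_{\la^{(i+1)},\,\la^{(i-1)}+1},\qquad i=1,\dots,r-1.
\]
For $q\in\R^{r-1}$, let $\psi_q$ be the character of $N'$ with
$d\psi_q(E_{a,a+1})=\tau$ and $d\psi_q(Y_i)=\tau q_i$. Zero values of $q_i$ are
allowed. Let $\F_q$ be the space of smooth functions on $G$ with
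$f(vg)=\psi_q(v)f(g)$ for $v\in N'$. Let $\F_q^c$ be the subspace of functions
whose support meets $U$ in a compact set. If $f$ is smooth and left
$(N,\psi)$-equivariant, then
\[
f^y(g)=f(wyg)
\]
belongs to $\F_q$ with $q_i=y_{i+1}/y_i$.

Let $\Delta_i(g)$ be the sum of the squares of the maximal minors of the first
$\la^{(i)}$ rows of $g$, and
\begin{equation}\label{Delta}
\Delta=\Delta_1\cdots\Delta_{r-1}.
\end{equation}
This is a positive left $N'$-invariant polynomial on $G$. Denote by $R_D$ the right
derivative by $D\in\U(\g)$. Then
\begin{equation}\label{Deltabound}
|R_D\Delta|\le C_D\,\Delta\ \text{ on }G,\qquad
\Delta(u)\ge1+\sum_{a<b}u_{ab}^2\ \text{ on }U.
\end{equation}
Indeed, $R_D\Delta_i$ is a quadratic form in the same minors as $\Delta_i$, and
each coordinate $u_{ab}$ of $U$ is, up to sign, one of the minors for some $i$.

\subsection{The module $\M$}
For $D=X_1\cdots X_k$ with real $X_j$, write
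\[
f(D;g)=\der_{t_1}\!\cdots\der_{t_k}f(e^{t_1X_1}\cdots e^{t_kX_k}g)\big|_{t=0},
\]
and extend linearly to $\U(\g)$. Then
\begin{equation}\label{leftright}
(R_{D'}f)(D;g)=f\bigl(D\Ad(g)D';g\bigr).
\end{equation}
For $D\in\U(\g)$ and $h\in\C[U]$, define a family of functionals on the spaces
$\F^c_q$ by
\[
\bra D\otimes h,f\ket=\int_Uf(D;u)\,h(u)\,\overline{\psi(u)}\,du.
\]
Let $\M$ be the $\C[q]$-span of these families. Assign the degrees
\[
\deg E_{ab}=1+a-b,\qquad \deg u_{ab}=b-a,\qquad \deg q_i=\la_i+\la_{i+1}.
\]
Note that $\deg Y_i=\deg q_i\ge2$. On $\U(\g)$ these degrees define the Kazhdan
filtration, in which a commutator lowers the total degree by one. Let $\M_k$ be
spanned by the elements $q^dE_{a_1b_1}\cdots E_{a_jb_j}\otimes h$ of total degree
at most $k$, where $h$ is a monomial.

\begin{lem}\label{normal}
Let $D$ run over the ordered monomials of $\U(\bar\gb_L)$ and $h$ over the
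monomials of $\C[U]$. The elements $q^dD\otimes h$ form a basis of $\M$, and those
of degree at most $k$ form a basis of $\M_k$. In particular, $\M_k=0$ for $k<0$.
\end{lem}

\begin{proof}
Equivariance and integration by parts give
\begin{equation}\label{rel}
\begin{aligned}
XD\otimes h&=d\psi_q(X)\,D\otimes h,&&X\in\n',\\
DX\otimes h&=D\otimes\bigl(d\psi(X)h-X^lh\bigr),&&X\in\gu,
\end{aligned}
\end{equation}
where $X^lh(u)=\der_th(e^{tX}u)|_{t=0}$. For $X=E_{ab}$, the scalars $d\psi_q(X)$
and $d\psi(X)$ either vanish or have the degree of $X$, and $X^l$ has degree
$\deg X-1$. So these relations do not increase the degree. With the
Poincar\'e--Birkhoff--Witt theorem, they give the spanning statements. The product
map $N'\times\bar B_L\times U\to G$ is an open embedding, so $f$ can be any
compactly supported smooth function on $\bar B_L\times U$. This gives linear
independence.
\end{proof}

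For $m\in\M$, define $mD$ and $m\Delta$ by
$\bra mD,f\ket=\bra m,R_Df\ket$ and $\bra m\Delta,f\ket=\bra m,\Delta f\ket$.

\begin{lem}\label{action}
These operations preserve $\M$, so $\M$ is a right $\U(\g)[q]$-module. We have
$\M_kE_{ab}\subset\M_{k+\deg E_{ab}}$. For $X\in\n$, we have
$\M_k\bigl(X-d\psi(X)\bigr)\subset\M_{k-1}$.
\end{lem}

\begin{proof}
For $\Delta$, use the Leibniz rule. For $E_{ab}$, use \eqref{leftright} and the
formula $\Ad(u)E_{ab}=\sum u_{ca}(u^{-1})_{bd}E_{cd}$, which is homogeneous of
degree $\deg E_{ab}$. Changes of variables in the integral over $U$, together with
\eqref{rel}, give
\begin{equation}\label{nact}
(D\otimes h)\bigl(X-d\psi(X)\bigr)=
\begin{cases}
-D\otimes X^rh,&X\in\gu,\\
[D,X]\otimes h+D\otimes X^ch,&X\in\n_L.
\end{cases}
\end{equation}
Here $X^rh$ and $X^ch$ are the derivatives of $h(ue^{tX})$ and
$h(e^{tX}ue^{-tX})$ at $t=0$. Each term on the right has smaller degree than
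$D\otimes h$.
\end{proof}

\subsection{Whittaker vectors}
Let $\V$ be the space of $m\in\M$ with $mX=d\psi(X)m$ for all $X\in\n$. It is a
$Z(\g)[q]$-module. For $z\in Z(\gl)$, put $m_z=z\otimes1$. Thus $m_1$ is the
Kloosterman integral.

For $c\in Z(\g)$ there is a unique $\bar c\in Z(\gl)$ with
$c-\bar c\in\bar\gu\,\U(\g)$. We normalize the Harish-Chandra isomorphisms
\[
Z(\g)=\C[x_1,\dots,x_n]^{S_n},\qquad Z(\gl)=\C[x_1,\dots,x_n]^{S_\la}
\]
so that $c$ acts on $V_\chi$ by $c(\mu)$ and $c\mapsto\bar c$ is the inclusion. The
identity matrix $\mathbf 1_i$ of the $i$-th block then becomes
\begin{equation}\label{center}
\mathbf 1_i=x(\Imin_i)+\varrho_i,\qquad\text{where }\
\varrho(y)=\prod_i|y_i|^{\varrho_i}.
\end{equation}
Fix a homogeneous basis $z_1=1,z_2,\dots$ of $Z(\gl)$ over $Z(\g)$. It has $|\Il|$
elements.

\begin{prop}\label{free}
The elements $m_{z_j}$ form a basis of $\V$ over $Z(\g)[q]$. Every element of
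$\V\cap\M_k$ equals $\sum_jm_{z_j}c_j$ with $c_j\in Z(\g)[q]$ of total degree at
most $k-\deg z_j$.
\end{prop}

\begin{proof}
Expand $m\in\V$ in the basis of Lemma \ref{normal}. By the first line of
\eqref{nact}, only $h=1$ occurs. By the second line, the coefficient of each $q^d$
is a Whittaker vector of the module
\[
\U(\gl)\Big/\sum_{X\in\n_L}\bigl(X-d\psi(X)\bigr)\U(\gl)\ \cong\ \U(\bar\gb_L).
\]
By Kostant's theorem \cite[Section 2.4]{Ko}, $Z(\gl)$ maps isomorphically onto
these Whittaker vectors, and the Kazhdan filtration induces on $Z(\gl)$ the
filtration by degree. Hence $z\mapsto m_z$ is a $\C[q]$-linear isomorphism
$Z(\gl)[q]\to\V$ of filtered spaces.

For $c\in Z(\g)$ we have $m_zc=zc\otimes1$ by \eqref{leftright}. Since $d\psi_q$
vanishes on $\bar\gu$ at $q=0$,
\begin{equation}\label{modq}
m_zc\equiv m_{z\bar c}\pmod{q_1,\dots,q_{r-1}}.
\end{equation}
Also, $c$ has weight zero, so it raises the filtration by at most $\deg c$. Now let
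$m\in\V\cap\M_k$. By \eqref{modq}, there are $c_j\in Z(\g)$ of degree at most
$k-\deg z_j$ such that $m-\sum m_{z_j}c_j$ vanishes at $q=0$. This difference
equals $\sum q_im^{(i)}$ with $m^{(i)}\in\V\cap\M_{k-\deg q_i}$. Induction on $k$
proves the second assertion.

If $\sum m_{z_j}c_j=0$ were a nontrivial relation, then by \eqref{modq} its part of
lowest order in $q$ would be a nontrivial relation among the $z_j$. So the
$m_{z_j}$ form a basis.
\end{proof}

\begin{thm}\label{finite}
The elements $m_{z_j}$ generate $\M$ over $\U(\g)[q]$.
\end{thm}

\begin{proof}
By Lemmas \ref{normal} and \ref{action}, the operators $X-d\psi(X)$, $X\in\n$, are
locally nilpotent on $\M$. By the theorem of Kostant and Skryabin \cite{Ko,Sk},
every $\U(\g)$-module with this property is generated by its Whittaker vectors.
Now apply Proposition \ref{free}.
\end{proof}

\section{Bessel functions}\label{sBessel}

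\subsection{Functions of moderate growth}

\begin{prop}\label{parts}
Given $m\in\M$ and $k\ge0$, there are finitely many $D_\alpha\in\U(\g)$ and
functions $h_\alpha(u,q)$, smooth in $u$ and polynomial in $q$, such that
$h_\alpha=O(\Delta(u)^{-k})$ locally uniformly in $q$ and
\begin{equation}\label{formula}
\bra m,f\ket=\sum_\alpha\int_U(R_{D_\alpha}f)(u)\,h_\alpha(u,q)\,du
\qquad\text{for all }f\in\F^c_q.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{leftright}, each $m_{z_j}$ has a presentation \eqref{formula} in which
every $h_\alpha$ is a polynomial times $\overline\psi$. By \eqref{Deltabound},
these finitely many functions are $O(\Delta^{k_0})$ for some $k_0$. Take an integer
$k'\ge k+k_0$. By Theorem \ref{finite}, $m\Delta^{k'}=\sum_jm_{z_j}D'_j$ with
$D'_j\in\U(\g)[q]$. Therefore
\[
\bra m,f\ket=\sum_j\bigl\bra m_{z_j},R_{D'_j}(\Delta^{-k'}f)\bigr\ket.
\]
Apply the Leibniz rule. By \eqref{Deltabound}, all right derivatives of
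$\Delta^{-k'}$ are $O(\Delta^{-k'})$.
\end{proof}

Call $f\in\F_q$ \emph{moderate} if there is $k_1$ such that
$|R_Df|\le C_D\Delta^{k_1}$ on $U$ for every $D\in\U(\g)$. Call a family
\emph{uniformly moderate} if $k_1$ and the constants $C_D$ can be chosen
independently of its member.

Let $f$ be moderate. The functions $f_R=\phi(\Delta/R)f$, $R\ge1$, belong to
$\F_q^c$. They are uniformly moderate by \eqref{Deltabound}, and they agree with
$f$ where $\Delta/R$ is small. Apply \eqref{formula} to $f_R$ with $k$ large. We
see that the limit
\[
\bra m,f\ket:=\lim_{R\to\infty}\bra m,f_R\ket
\]
exists, with error $O(R^{-A})$ for every $A$. The limit is given by
\eqref{formula} for all $k$ sufficiently large in terms of $k_1$.

\begin{cor}\label{cont}
{\rm(i)} Let $f_\nu\in\F_{q_\nu}$ be uniformly moderate and let $f\in\F_q$. If
$q_\nu\to q$ and $R_Df_\nu\to R_Df$ pointwise on $U$ for all $D$, then
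$\bra m,f_\nu\ket\to\bra m,f\ket$.

{\rm(ii)} If $f$ and its derivatives depend holomorphically on a parameter, and $f$
is locally uniformly moderate, then $\bra m,f\ket$ is holomorphic in that
parameter.

{\rm(iii)} For moderate $f$, we have $\bra mD,f\ket=\bra m,R_Df\ket$.
\end{cor}

\begin{proof}
Parts (i) and (ii) follow from \eqref{formula} by dominated convergence. For (iii),
apply (i) to $R_Df_R\to R_Df$.
\end{proof}

\subsection{The functions $K_\la$}
Let $m\in\V$. For $F\in V_\chi$, the function $W_F^y$ is moderate. The functional
$F\mapsto\bra m,W_F^y\ket$ is continuous by \eqref{formula}. By Corollary
\ref{cont}(iii) it is equivariant under $\n$, hence under $N$. By (W1), there is a
number $K[m](y;\chi)$ such that
\begin{equation}\label{Kdef}
\bra m,W_F^y\ket=K[m](y;\chi)\,W_F(1)\qquad\text{for all }F\in V_\chi.
\end{equation}
Put $K_\la=K[m_1]$. If $V$ is a generic irreducible quotient of $V_\chi$, put
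$K_\la(y;V)=K_\la(y;\chi)$. By (W2), equation \eqref{Kdef} for $m=m_1$ is the
asymptotic formula of Theorem \ref{th1}.

\begin{prop}\label{entire}
The functions $K[m](y;\chi)$ are entire in $\mu$. For every permutation $\sigma$,
we have $K_\la(y;\sigma\chi)=K_\la(y;\chi)$.
\end{prop}

\begin{proof}
Near any $\mu$ there is a holomorphic family of vectors $F$ with $W_F(1)\ne0$. So
the first claim follows from Corollary \ref{cont}(ii). For generic dominant $\mu$,
formula \eqref{FE} shows that $W_{M_\sigma F}$ is a nonzero multiple of $W_F$. This
gives the second claim for such $\mu$, and analytic continuation gives it for all
$\mu$.
\end{proof}

\subsection{Interchange of integrals}
Let $\omega\mapsto W_\omega$ be a measurable family, where $W_\omega$ lies in the
Whittaker model of an irreducible generic representation $V_\omega$. We call
$f=\int W_\omega\,d\omega$ a \emph{wave packet} if, for some $k$ and all
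$D\in\U(\g)$,
\[
\int\sup_{g\in G}\,\|g\|^{-k}\,|R_DW_\omega(g)|\;d\omega<\infty .
\]

\begin{thm}\label{interchange}
For every wave packet $f$,
\[
\lim_{R\to\infty}\int_Uf(wyu)\,\phi\bigl(\Delta(u)/R\bigr)\,\overline{\psi(u)}\,du
=\int K_\la(y;V_\omega)\,W_\omega(1)\,d\omega,
\]
and the right-hand side converges absolutely. If the Kloosterman integral of $f$
converges absolutely, it equals the left-hand side.
\end{thm}

\begin{proof}
The left-hand side is $\bra m_1,f^y\ket$. Write it in the form \eqref{formula} with
$k$ large. The resulting integral over $(u,\omega)$ converges absolutely. Integrate
over $u$ first and use \eqref{Kdef}. The last claim holds by dominated
convergence.
\end{proof}

\begin{rem}
The test functions of the Kuznetsov formula are wave packets. For example, let
$f(g)=\int_N\varphi(vg)\overline{\psi(v)}\,dv$ with $\varphi\in C_c^\infty(G)$. The
Whittaker--Plancherel expansion of $f$ over the tempered dual, including its
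discrete series components, satisfies the condition above, see
\cite[Section 2.14]{BP}. The Kloosterman integral of $f$ has compact support. So
Theorem \ref{interchange} gives the spectral expansion of the Kloosterman integrals
of every such $\varphi$.
\end{rem}

\section{Differential equations for Bessel functions}\label{sODE}

\subsection{The system}
Let $\KK(y;\chi)$ be the column vector with entries
$\varrho(y)^{-1}K[m_{z_j}](y;\chi)$. For $I\in\Il$, let $\ff_I(\mu)$ be the column
vector with entries $z_j(\mu_I)$. The vectors $\ff_I(\mu)$ form a basis when the
$\mu_a$ are distinct.

\begin{lem}\label{system}
The vector $\KK$ solves a compatible system
\begin{equation}\label{ode}
y_i\,\der_{y_i}\KK=A_i(q;\mu)\,\KK,\qquad i=1,\dots,r.
\end{equation}
The matrices $A_i$ do not depend on $\varepsilon$. The entry $(j,k)$ of $A_i$ is a
polynomial in $q$ and $\mu$, symmetric in $\mu$, of total degree at most
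$1+\deg z_j-\deg z_k$. Moreover, $\sum_iA_i=\mu_1+\dots+\mu_n$ and
$A_i(0;\mu)\,\ff_I(\mu)=\mu(I_i)\,\ff_I(\mu)$.
\end{lem}

\begin{proof}
Define commuting operators $\theta_i$ on $\V$ by
$\theta_i(q^dm_z)=(y_i\der_{y_i}q^d)\,m_z+q^dm_{\mathbf 1_iz}$. Differentiation
under the integral sign gives
\begin{equation}\label{theta}
y_i\der_{y_i}\bra m,f^y\ket=\bra\theta_im,f^y\ket,\qquad m\in\V,
\end{equation}
whenever the integrals have compact support, locally uniformly in $y$. By the proof
of Lemma \ref{normal}, the pairings with such functions $f^y$ separate the elements
of $\V$. Since $(R_cf)^y=R_c(f^y)$, it follows that $\theta_i$ commutes with
$Z(\g)$.

Apply \eqref{theta} to $f(g)=W_F(g)\,\phi\bigl(\Delta(w^{-1}g)/R\bigr)$ and let
$R\to\infty$. The ratio $\Delta(yg)/\Delta(g)$ depends only on $y$, so the pairings
converge locally uniformly in $y$. Hence $y_i\der_{y_i}K[m]=K[\theta_im]$. Also,
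$K[mc]=c(\mu)K[m]$ for $c\in Z(\g)$.

Expand $(\theta_i-\varrho_i)m_{z_j}$ by Proposition \ref{free}. This gives
\eqref{ode} and the degree bound. The system is compatible because $\V$ is free
over $Z(\g)[q]$ and the $\theta_i$ commute. The sum of the $A_i$ is as stated
because $\sum\mathbf 1_i\in Z(\g)$. The last formula follows from \eqref{center}
and \eqref{modq}.
\end{proof}

\subsection{Levelt solutions}
Use the coordinates $q_1,\dots,q_{r-1},y_r$. Then $q_i\der_{q_i}\KK=B_i\KK$, where
$B_i=-(A_1+\dots+A_i)=\sum_dB_{i,d}\,q^d$. The joint eigenvalues of the commuting
matrices $B_{i,0}$ are the vectors
\[
e_I(\mu)=-\bigl(\mu(I^{(1)}),\dots,\mu(I^{(r-1)})\bigr),\qquad I\in\Il.
\]
For generic $\mu$, they are distinct modulo $\Z^{r-1}$.

\begin{lem}\label{Levelt}
For generic $\mu$, system \eqref{ode} has the basis of solutions
\[
\prod_i|y_i|^{\mu(I_i)}\sum_{d\in\Z^{r-1}_{\ge0}}\ff_{I,d}(\mu)\,q^d,\qquad
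\ff_{I,0}=\ff_I,\quad I\in\Il,
\]
on each component of $(\R^\times)^r$. The series converge for all $q$, locally
uniformly in $(q,\mu)$. The coefficients $\ff_{I,d}$ are rational in $\mu$ and have
the following properties.

{\rm(i)} Every polar divisor of $\ff_{I,d}$ is a resonance hyperplane on which
$e_{I'}-e_I$ is a nonzero vector of $\Z^{r-1}_{\ge0}$ for some $I'$. The order of
the pole along a given hyperplane is bounded independently of $d$.

{\rm(ii)} If $d\ne0$ and the $\mu_a$ are distinct, the first entry of
$\ff_{I,d}(t\mu)$ is $O(1/t)$ as $t\to\infty$.
\end{lem}

\begin{proof}
Take a linear combination of the equations, with coefficients $\xi\in\C^{r-1}$. It
gives the recursion
\begin{equation}\label{rec}
\xi\cdot(e_I+d-B_0)\,\ff_{I,d}=\sum_{0<d'\le d}(\xi\cdot B_{d'})\,\ff_{I,d-d'},
\end{equation}
where $B_d=(B_{1,d},\dots,B_{r-1,d})$. For generic $\mu$ and general $\xi$, the
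matrix on the left is invertible for all $d\ne0$, so the recursion has a unique
solution. Apply $q_i\der_{q_i}-B_i$ to the resulting series. By compatibility, we
get a solution of the same recursion with zero leading term, which must vanish. So
all the equations hold, and \eqref{rec} holds for every $\xi$.

Suppose that at some $\mu$ we have $e_I+d\ne e_{I'}$ for all $I'$. Then the matrix
on the left of \eqref{rec} is invertible at this $\mu$ for some $\xi$. Induction on
$d$ gives the location of the poles.

Now take $\xi=(1,\dots,1)$. On a compact set of $\mu$, the matrix on the left is
invertible for large $|d|$, with inverse $O(1/|d|)$. Only finitely many $B_{d'}$
are nonzero. This gives the convergence and the bound on the orders of the poles.

For (ii), put $S_t=\operatorname{diag}(t^{\deg z_j})$. Then
$S_t^{-1}\ff_{I'}(t\mu)=\ff_{I'}(\mu)$ for all $I'$. After conjugation by $S_t$,
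the matrix on the left of \eqref{rec} at $t\mu$ has these fixed eigenvectors. Its
eigenvalues are $|d|+t\,\xi\cdot(e_I-e_{I'})$, so its inverse stays bounded as
$t\to\infty$. For $d'\ne0$, Lemma \ref{system} gives
\[
S_t^{-1}B_{d'}(t\mu)S_t=O\bigl(t^{\,1-\deg q^{d'}}\bigr)=O(1/t).
\]
By induction, $S_t^{-1}\ff_{I,d}(t\mu)=O(1/t)$ for $d\ne0$. Finally, $\deg z_1=0$.
\end{proof}

Denote by $\tilde J_I(q;\mu)=1+O(q)$ the first entry of
$\sum_d\ff_{I,d}(\mu)q^d$. Since the $A_i$ are symmetric in $\mu$, a permutation
of the $\mu_a$ permutes the series $\tilde J_I$.

\subsection{Principal term}

\begin{prop}\label{principal}
If $\mu$ is dominant, then
\[
\lim_{q\to0}\ \frac{K_\la(y;\chi)}{\varrho(y)\,\chi(y)}
=\prod_{a\prec_{\Imin}b}\gamma(\chi_a,\chi_b),
\]
where $\chi(y)=\prod_i\prod_{a\in\Imin_i}\chi_a(y_i)$.
\end{prop}

\begin{proof}
Let $F\in V_\chi$. For $q\in\R^{r-1}$, define $F_q\in\F_q$ by
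\[
F_q(g)=\int_{N'}F(w_Lvg)\,\overline{\psi_q(v)}\,dv .
\]
A change of variables in the Jacquet integral gives
$W_F^y=\varrho(y)\chi(y)F_q$. Every right derivative of $F$ is bounded by a
multiple of the spherical vector of $V_{|\chi|}$. The integral of that vector over
$N'$ converges and has polynomial growth in $g$. Hence the family $F_q$ is
uniformly moderate, and $R_DF_q\to R_DF_0$ pointwise as $q\to0$. By Corollary
\ref{cont}(i) and \eqref{Kdef},
\begin{equation}\label{limit}
\ell_\chi(F)\,\frac{K_\la(y;\chi)}{\varrho(y)\chi(y)}\ \longrightarrow\
\bra m_1,F_0\ket .
\end{equation}

For a vector $F'$ of any principal series $V_{\chi'}$, put
\[
TF'(g)=\int_{N_L}F'(w_0vg)\,\overline{\psi(v)}\,dv .
\]
This integral converges if $\Re\mu'$ decreases strictly within each of the
consecutive blocks of sizes $\la_r,\dots,\la_1$. On this convex domain, $TF'$ is a
holomorphic and locally uniformly moderate family in $\F_0$, by the same estimate
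as above. For dominant $\mu'$, all integrals converge absolutely, and $N=N_LU$
gives $\bra m_1,TF'\ket=\ell_{\chi'}(F')$. By Corollary \ref{cont}(ii), this
identity holds on the whole domain.

The parameter of $w\chi$ lies in that domain. Integrating first over $\bar U$ in
the definition of $F_0$, we find $F_0=TM_wF$. So the limit in \eqref{limit} is
$\ell_{w\chi}(M_wF)$, and \eqref{FE} completes the proof.
\end{proof}

\begin{cor}\label{expansion}
For generic $\mu$, we have
$K_\la(y;\chi)=\varrho(y)\sum_IC_I(y;\chi)\,\tilde J_I(q;\mu)$.
\end{cor}

\begin{proof}
Fix $\varepsilon$ and the signs of the $y_i$. By Lemma \ref{Levelt},
\[
K_\la=\varrho(y)\sum_Ic_I\,\tilde J_I(q;\mu)\prod_i|y_i|^{\mu(I_i)},
\]
where the $c_I$ are holomorphic on the connected set of generic $\mu$. The
expansion is unique because the $e_I$ are distinct modulo $\Z^{r-1}$. For dominant
$\mu$ and $I\ne\Imin$, the vector $\Re(e_I-e_{\Imin})$ is nonzero and has
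nonnegative entries. So Proposition \ref{principal} gives the term $I=\Imin$ for
dominant $\mu$, and analytic continuation gives it for all generic $\mu$. The other
terms follow from the symmetry in Proposition \ref{entire}.
\end{proof}

\section{Comparison with hypergeometric solutions}\label{sCompare}

\subsection{The $K$-theory class}
Write $y_i=(-1)^{\eta_i}|y_i|$ with $\eta_i\in\{0,1\}$. Consider variables
$s_1,\dots,s_n$ and $\zeta_{i,k}$, where $1\le i\le r$ and $1\le k\le\la_i$. Put
\begin{equation}\label{label}
P(\zeta;s)=\sum_{I\in\Il}\,
\frac{\prod_i\prod_{a\in I_i}s_a^{\eta_i}}{\prod_{a\prec_Ib}(s_a-s_b)}\,
\prod_{i<j}\,\prod_{k=1}^{\la_i}\,\prod_{b\in I_j}(\zeta_{i,k}-s_b^2).
\end{equation}
This function is symmetric in $s$ and has at most simple poles on the hyperplanes
$s_a=s_b$. Hence it is a polynomial. It is $S_\la$-invariant in $\zeta$. At
$\zeta=s_I^2$ only the summand $I$ survives, so
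\begin{equation}\label{Pvalue}
P(s_I^2;s)=\prod_i\prod_{a\in I_i}s_a^{\eta_i}\prod_{a\prec_Ib}(s_a+s_b).
\end{equation}
Choose $\log(\pm\tau)=\log2\pi\pm\tau/4$, and set
\begin{gather*}
s_a=(-1)^{\varepsilon_a}e^{\tau\mu_a/2},\\
\log p_i=\log|y_i|-\eta_i\tau/2-(n-\la^{(i)})\log\tau+\la^{(i-1)}\log(-\tau).
\end{gather*}

\begin{prop}\label{Kclass}
With these substitutions,
\[
\sum_IC_I(y;\chi)\,J_I(Q;\mu)=\sum_IP(e^{\tau\mu_I};s)\,\Psi_I(p;\mu).
\]
In particular, the left-hand side is entire in $\mu$.
\end{prop}

\begin{proof}
The values of $Q_i$ in \eqref{Qrho} and \eqref{PsiI} agree. We have
\begin{align*}
\gamma(\chi_a,\chi_b)&=\Gamma(\mu_a-\mu_b)\,\tau^{-\mu_a}(-\tau)^{\mu_b}\,(s_a+s_b),\\
\chi_a(y_i)&=|y_i|^{\mu_a}e^{-\eta_i\tau\mu_a/2}\,s_a^{\eta_i}.
\end{align*}
Since $s_a^2=e^{\tau\mu_a}$, formula \eqref{Pvalue} gives the identity term by
term. The coefficients of $P$, as a polynomial in $\zeta$, are entire in $\mu$. So
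Theorem \ref{TVthm}(ii) applies.
\end{proof}

\subsection{Identification of the series}

\begin{thm}\label{rigid}
For all $I\in\Il$, we have $\tilde J_I(q;\mu)=J_I(Q;\mu)$, where
$Q_i=\tau^{\la_i}(-\tau)^{\la_{i+1}}q_i$.
\end{thm}

\begin{proof}
Write $\tilde J_I-J_I=\sum_dD_{I,d}(\mu)\,q^d$. The coefficients are rational
functions that do not depend on $\varepsilon$, and $D_{I,0}=0$. Suppose that
$D_{I,d}\ne0$, where $|d|$ is minimal among all pairs $(I,d)$.

By Lemmas \ref{decayJ} and \ref{Levelt}(ii), $D_{I,d}(t\mu)\to0$ as $t\to\infty$.
So $D_{I,d}$ is not a polynomial and has a polar divisor $H$. By Theorem
\ref{TVthm}(i) and Lemma \ref{Levelt}(i), $H$ is a resonance hyperplane on which
\[
e_{I'}-e_I=d'\in\Z^{r-1}_{\ge0}\setminus\{0\}\qquad\text{for some }I'.
\]
For a pole $\mu_a-\mu_b\in\Z_{>0}$ of $J_I$, the partition $I'$ is obtained from
$I$ by exchanging $a$ and $b$.

Choose $\mu^0\in H$ that lies on no other resonance hyperplane and is not a zero of
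the numerator of $D_{I,d}$. Restrict to a line $\mu=\mu^0+t\nu$ transversal to $H$.
Then $D_{I,d}$ has a pole at $t=0$. At most one unordered pair $\{a,b\}$ has
$\mu^0_a-\mu^0_b\in\Z$. So we can choose $\varepsilon$ with $s_a+s_b\ne0$ at
$\mu^0$ for all $a\ne b$. Then $1/C_I$ is holomorphic at $t=0$.

Take $y_r=1$ and all $q_i>0$, so that $C_{I''}=c_{I''}(\mu)\,q^{e_{I''}(\mu)}$ for
every $I''\in\Il$. By Propositions \ref{entire} and \ref{Kclass} and Corollary
\ref{expansion}, the function
\[
\sum_{I'',\,d''}c_{I''}(\mu)\,D_{I'',d''}(\mu)\,q^{\,e_{I''}(\mu)+d''}
\]
is holomorphic at $t=0$. Multiply it by $t^k$, $k\ge0$, and integrate over a small
circle around $t=0$. The series converges uniformly on the circle, so we may
integrate term by term. The term $(I'',d'')$ contributes
$q^{\,e_{I''}(\mu^0)+d''}$ times a polynomial in the $\log q_i$. The degrees of
these polynomials are bounded, because the orders of the poles are bounded. The
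result is a finite combination of powers of $q$ and $\log q$ with convergent power
series as coefficients, and it vanishes identically. Therefore the contributions
with any given exponent add up to zero.

By Lemma \ref{pairs}, the only terms with exponent $e_I(\mu^0)+d$ are $(I,d)$ and,
possibly, $(I',d-d')$. The second term vanishes because $|d-d'|<|d|$. So the
residue of $t^kC_ID_{I,d}$ at $t=0$ is zero for every $k\ge0$. Thus $C_ID_{I,d}$ is
holomorphic at $t=0$, and so is $D_{I,d}$. This is a contradiction.
\end{proof}

Corollary \ref{expansion} and Theorem \ref{rigid} give \eqref{main} for generic
$\mu$. Both sides are entire in $\mu$, so Theorem \ref{th2} is proved.

\begin{rem}
By Proposition \ref{Kclass}, the function $K_\la/\varrho$ is a coordinate of the
solution of the quantum differential equations that \cite{TV} attaches to the
class \eqref{label}. Multiplying $\chi_a$ by the character $t\mapsto t$ shifts
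$\mu_a$ by one and does not change $s$. Under these shifts, the same solution
satisfies the $qKZ$ difference equations of \cite{TV}.
\end{rem}

\subsection{Example $\la=(m,n-m)$}\label{example}
Here the flag variety is a Grassmannian, and $Q=\tau^m(-\tau)^{n-m}y_2/y_1$. Put
\[
H_a(Q)=\sum_{l=0}^\infty
\frac{\bigl((-1)^{m-1}Q\bigr)^l}{\prod_{c=1}^n(1+\mu_c-\mu_a)_l}\,,
\qquad a=1,\dots,n.
\]
These are ${}_0F_{n-1}$ series. The identity $(1+x)_k(1-x)_{-k}=(-1)^k(x+k)/x$
turns \eqref{JI} into
\[
J_I(Q;\mu)=\frac{\det\bigl((\mu_a-Q\,\der_Q)^{k-1}H_a(Q)\bigr)}
{\det\bigl(\mu_a^{k-1}\bigr)}\,,
\]
where the rows are indexed by $a\in I_1$ and the columns by $k=1,\dots,m$. So
$K_\la$ is a sum of $\binom nm$ Wronskians. For $m=1$, it is a sum of $n$ series
${}_0F_{n-1}$, as for the Voronoi kernel in \cite{Q}.

\section{The group $GL(n,\C)$}\label{sComplex}

Let $G=GL(n,\C)$ and $\psi(v)=\exp\tau\sum_a(v_{a,a+1}+\bar v_{a,a+1})$. Use twice
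the Lebesgue measure in each coordinate, and define $\Delta$ using the squared
absolute values of the minors. The characters are
$\chi_a(t)=t^{\mu_a}\bar t^{\,\mu'_a}$ with $\mu_a-\mu'_a\in\Z$. Define $C_I$ by
\eqref{CI} with
\[
\gamma(\chi_a,\chi_b)=\chi_a(-1)\,(2\pi)^{1-s-s'}\,(\sqrt{-1}\,)^{s-s'}\,
\frac{\Gamma(s)}{\Gamma(1-s')}\,,\qquad s=\mu_a-\mu_b,\quad s'=\mu'_a-\mu'_b.
\]
Keep the notation \eqref{Qrho}, now with $y_i\in\C^\times$, and put
$Q'_i=\tau^{\la_i}(-\tau)^{\la_{i+1}}\bar q_i$.

\begin{thm}\label{complex}
Theorem \ref{th1} holds for $GL(n,\C)$. For fixed $\mu-\mu'$, the Bessel function
is entire in $\mu$ and equals
\[
K_\la(y;\chi)=\varrho(y)^2\sum_{I\in\Il}C_I(y;\chi)\,J_I(Q;\mu)\,J_I(Q';\mu').
\]
\end{thm}

\begin{proof}
The complexified Lie algebra is the sum of a holomorphic and an antiholomorphic
copy of $\g$. Relations \eqref{rel} and \eqref{leftright} hold in each copy with
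the same constants. So the module of distributions is $\M\otimes\M$ over
$\C[q,\bar q]$, and it is finitely generated by Theorem \ref{finite}.

Facts (W1)--(W3) hold over $\C$, where dominance refers to $\mu+\mu'$. The integral
\eqref{Tate} becomes
$\chi_1(-1)\int_\C(\chi_1/\chi_2)(t)\,e^{\tau(t+\bar t)}|t|^{-2}dt$, which is the
factor $\gamma$ above. Hence Section \ref{sBessel} and Proposition \ref{principal}
apply without change, with $\varrho^2$ in place of $\varrho$.

The array $\varrho^{-2}K[m_{z_j}\otimes m_{z_k}]$ solves \eqref{ode} in $y$, with
parameter $\mu$, with respect to the index $j$. It solves \eqref{ode} in $\bar y$,
with parameter $\mu'$, with respect to the index $k$. By Lemma \ref{Levelt} and
Theorem \ref{rigid}, for generic $\mu$ the function $K_\la/\varrho^2$ is a linear
combination of the products
\[
J_I(Q;\mu)\,J_{I'}(Q';\mu')\prod_iy_i^{\,\mu(I_i)}\,\bar y_i^{\,\mu'(I'_i)},
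\qquad I,I'\in\Il.
\]
Each product is an eigenvector of the monodromy, with trivial eigenvalue only for
$I=I'$. Since $K_\la$ is single-valued, only the terms with $I=I'$ occur. Their
coefficients are found from the principal term and the symmetry in $\chi$, as in
Corollary \ref{expansion}.
\end{proof}

\appendix

\section{Resonances}\label{app}

\begin{lem}\label{pairs}
Suppose that $\mu^0$ lies on exactly one resonance hyperplane. Then for each
$I\in\Il$ there is at most one $I'\ne I$ with
$e_{I'}(\mu^0)-e_I(\mu^0)\in\Z^{r-1}$.
\end{lem}

\begin{proof}
Let the hyperplane be $\mu(A)-\mu(B)=k$, and let $I'$ be as in the statement. Each
component of $e_{I'}-e_I$ is a linear form $\mu(I^{(i)})-\mu(I'^{(i)})$ that takes
an integer value at $\mu^0$. So it equals $\theta_i\,\bigl(\mu(A)-\mu(B)\bigr)$
with $\theta_i\in\{0,\pm1\}$, and the vector $\theta$ is nonzero.

Suppose $c\in I_j\cap I'_{j'}$. The coefficient of $\mu_c$ in the $i$-th component
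is $[\,j\le i\,]-[\,j'\le i\,]$. As a function of $i$, it vanishes only if $j=j'$,
and otherwise it determines the pair $(j,j')$. This function equals $0$ for
$c\notin A\cup B$, equals $\theta$ for $c\in A$, and equals $-\theta$ for $c\in B$.
Hence $A$ lies in one block of $I$, the set $B$ lies in another, and $I'$ is
obtained from $I$ by exchanging $A$ and $B$.
\end{proof}

\end{document}
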